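\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\W{\mathbb W}
\def\d{\mathrm d}\def\e{\mathrm e}\def\Q{\mathbf Q}\def\K{\mathscr K}\def\N{\mathscr N}
\def\PP{\mathscr P}\def\ff{\frac}\def\nn{\nabla}\def\vv{\varepsilon}
\def\<{\langle}\def\>{\rangle}\def\ba{\mathbf a}\def\bb{\mathbf b}\def\bc{\mathbf c}
\def\sol{{\rm sol}}\def\gr{{\rm grad}}\def\dv{\operatorname{div}}
\allowdisplaybreaks
\title{\bf Exact Limits in Wasserstein Distance for Empirical Measures of Subordinated Diffusions in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We find the limit of the renormalized distance $\W_p(\mu_t,\mu)$ between the empirical and invariant measures of a non-symmetric subordinated diffusion on a compact $n$-dimensional manifold. The results hold for every $n\ge1$ and $p\in[1,\infty)$, with all moments, uniformly in the initial distribution, and without convexity of the boundary. Without subordination:
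\begin{enumerate}
\item[(1)] for $n\le3$, $\sqrt t\,\W_p(\mu_t,\mu)$ converges in law to a negative Sobolev norm of a Gaussian field;
\item[(2)] for $n=4$ and $n\ge5$ respectively, $\sqrt{t/\log t}\,\W_p(\mu_t,\mu)$ and $t^{1/(n-2)}\W_p(\mu_t,\mu)$ converge to a universal constant times an explicit functional of the invariant density.
\end{enumerate}
This proves a conjecture of Trevisan, Wang and Zhu.
\end{abstract}

\section{Introduction}

{\bf A. Background.} The empirical measure of an ergodic diffusion is the basic estimator of its invariant measure. On a compact $n$-dimensional manifold, the error in the Wasserstein distance $\W_p$ has order $t^{-1/2}$ for $n\le3$, $(t^{-1}\log t)^{1/2}$ for $n=4$, and $t^{-1/(n-2)}$ for $n\ge5$; see \cite{WZ,W,WWZ}, and \cite{WW,W} for subordinated processes.

Less is known about the limit of the renormalized distance. For $n\le3$ and $p=2$, when the boundary is empty or convex, it was found by Wang and Zhu \cite{WZ} for symmetric diffusions and by Wang \cite{W} for non-symmetric ones. The range of moments was enlarged in \cite{WWZ}. Deo \cite{Deo} obtained the limit law of $\W_1$ on tori of dimension $n\le3$. Trevisan, Wang and Zhu \cite{TWZ} settled the case $n=4$, $p=2$ on closed manifolds, and conjectured that the limit exists for all $n$ and $p$. For $n\ge5$, Mariani and Trevisan \cite{MT} bounded the upper limit for Brownian motion on the flat torus in terms of Brownian interlacements. They asked whether the limit exists, whether the distance concentrates, and what happens on weighted manifolds.

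\medskip\noindent
{\bf B. Aim of the paper.} We prove that the limit exists for all $n$ and $p$, and we identify it. The general results, for subordinated processes, are in Section 2. Here we describe the case without subordination, which is the setting of \cite[Theorems 1.1 and 1.2]{W}.

\medskip\noindent
{\bf C. The result for diffusions on compact manifolds.} Let $M$ be a compact connected smooth $n$-dimensional Riemannian manifold, whose boundary $\partial M$ is smooth or empty. Let $\rho$ be the distance, $\d x$ the volume, and $\PP$ the set of probability measures on $M$. For two measures of equal mass, $\W_p^p$ is the infimum of $\int\rho^p\d\pi$ over their couplings $\pi$.

Let $\mu=\e^V\d x\in\PP$ with $V\in C^2(M)$, and let $Z$ be a $C^1$ vector field with $\mu(Zf)=0$ for $f\in C^1(M)$. Let $X_t$ be the (reflecting) diffusion generated by
$$L=\hat L+Z,\qquad \hat L=\Delta+\nn V,$$
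with semigroup $P_t$, and let $\mu_t=\ff1t\int_0^t\delta_{X_s}\d s$. Let $(\lambda_i,\phi_i)_{i\ge1}$ be the nontrivial (Neumann) eigenvalues and orthonormal eigenfunctions of $-\hat L$ in $L^2(\mu)$. Put
$$\Xi(t)=t\sum_{i\ge1}\ff{\mu_t(\phi_i)^2}{\lambda_i},\qquad {\bf V}(u)=\int_0^\infty\mu(uP_su)\,\d s\quad(\mu(u)=0).$$
Write $\|\cdot\|_p$ for the norm of $L^p(\mu)$ and $p'=p/(p-1)$. For a signed measure $\xi$ of mass zero, let
$$\|\xi\|_{-1,p}=\sup\{\xi(u):\ u\text{ Lipschitz},\ \|\nn u\|_{p'}\le1\}.$$
We identify a function $f$ with $f\mu$. Let $E_p$ be the completion of $\{f\in C(M):\mu(f)=0\}$ in this norm.

\begin{thm}\label{T0} Let $p,q\in[1,\infty)$.
\begin{enumerate}
\item[$(1)$] If $n\le3$, then
$$\lim_{t\to\infty}\sup_{\nu\in\PP}\E^\nu\big|t\W_2(\mu_t,\mu)^2-\Xi(t)\big|^q=0 .$$
Moreover, $\sqrt t\,\W_p(\mu_t,\mu)$ converges in law to $\|\xi_\infty\|_{-1,p}$, where $\xi_\infty$ is the centered Gaussian element of $E_p$ with $\E\,\xi_\infty(u)^2=2{\bf V}(u)$. All moments converge uniformly in $\nu\in\PP$.
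\item[$(2)$] If $n=4$, there is $c_{4,p}\in(0,\infty)$, depending only on $p$, with $c_{4,2}^2=1/(8\pi^2)$ and
$$\lim_{t\to\infty}\sup_{\nu\in\PP}\E^\nu\bigg|\sqrt{\ff t{\log t}}\,\W_p(\mu_t,\mu)-c_{4,p}\Big(\int_M\e^{(1-\ff p2)V}\d x\Big)^{\ff1p}\bigg|^q=0 .$$
\item[$(3)$] If $n\ge5$, there is $c_{n,p}\in(0,\infty)$, depending only on $(n,p)$, with
$$\lim_{t\to\infty}\sup_{\nu\in\PP}\E^\nu\bigg|t^{\ff1{n-2}}\W_p(\mu_t,\mu)-c_{n,p}\Big(\int_M\e^{(1-\ff p{n-2})V}\d x\Big)^{\ff1p}\bigg|^q=0 .$$
\end{enumerate}
\end{thm}

\paragraph{Remark 1.1.} (1) The first assertion removes three restrictions from \cite[Theorem 1.1]{W}: the factor $\kappa$ for non-convex boundaries, the bound on $q$, and the density assumption on $\nu$ when $n=3$. The first and third are still present in \cite{WWZ}. Assertions (2) and (3) replace the two-sided bounds of \cite{W,WWZ} by limits. The dependence on $V$ in (3) is the one predicted in \cite{MT}.

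(2) Since ${\bf V}(u)=\|\nn L^{-1}u\|_2^2\le\|u\|_{-1,2}^2$, with equality for $Z=0$, Anderson's inequality shows that for $n\le3$ the drift $Z$ makes the limit law stochastically no larger, for every $p$. For $n\ge4$ the drift has no effect at leading order.

(3) The constants are given by the variational formulas \eqref{C2} and \eqref{C3}. We evaluate them only for $p=2$ in the critical dimension. We obtain no error rates, whereas \cite{TWZ} has one in its case, and we do not treat the abstract state spaces of \cite{W}.

\medskip
We use several known ideas. The reduction to a negative Sobolev norm goes back to \cite{AST,Le}. In the critical dimension, the constant is the value of a martingale problem indexed by logarithmic scale. A problem of this kind, with its dual and a truncation argument for $p=1$, was introduced by Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT} for i.i.d.\ points on the flat two-torus. We construct the competitors in physical space, so that only a finite-dimensional central limit theorem is needed.

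Above the critical dimension, the role of interlacements comes from \cite{MT}. Our constant is the mean transportation cost of Huesmann and Sturm \cite{HS}, and our lower bound is a compactness argument like that of Huesmann and Wachtel \cite{HW}. For Poisson points, the matching upper bound is known for $p=2$ \cite{GHT} and is left open in \cite{HW} for other $p$. Our upper bound comes from localizing with smooth weights (Lemma \ref{LW}).

\medskip\noindent
{\bf D. Plan.} Section 2 states the general results. Section 3 collects the common estimates and treats low dimensions. Sections 4 and 5 treat the critical and the higher dimensions. Section 6 gives examples.

\section{Main results for subordinated processes}

\subsection{The framework}
Let $B$ be a Bernstein function with $B(0)=0$ and
\begin{equation}\label{B}\lim_{r\to\infty}r^{-\alpha}B(r)=1\quad\text{for some }\alpha\in(0,1].\end{equation}
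Let $S_t^B$ be a subordinator independent of $X$, with $\E\e^{-rS_t^B}=\e^{-tB(r)}$. The process $X_t^B=X_{S_t^B}$ has semigroup $P_t^B$ and empirical measure $\mu_t^B$. Define $\Xi^B$ and ${\bf V}_B$ as above, using $\mu_t^B$ and $P_t^B$. For $n>2\alpha$, the kernel of $(-\Delta)^{-\alpha}$ on $\R^n$ is
$$\Phi_\alpha(z)=\ff1{\Gamma(\alpha)}\int_0^\infty(4\pi s)^{-\ff n2}\e^{-\ff{|z|^2}{4s}}s^{\alpha-1}\d s=A_\alpha|z|^{2\alpha-n}.$$
Throughout, $p,q\in[1,\infty)$.

\subsection{The subcritical case}
\begin{thm}\label{T1} Let $n<2+2\alpha$. There is a nonzero centered Gaussian element $\xi_\infty$ of $E_p$ with $\E\,\xi_\infty(u)^2=2{\bf V}_B(u)$ for Lipschitz $u$ with $\mu(u)=0$. For every initial distribution, $\sqrt t\,\W_p(\mu_t^B,\mu)\to\|\xi_\infty\|_{-1,p}$ in law, and
\begin{align*}
&\lim_{t\to\infty}\sup_{\nu\in\PP}\Big|t^{q/2}\E^\nu\big[\W_p(\mu_t^B,\mu)^q\big]-\E\|\xi_\infty\|_{-1,p}^q\Big|=0,\\
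&\lim_{t\to\infty}\sup_{\nu\in\PP}\E^\nu\big|t\W_2(\mu_t^B,\mu)^2-\Xi^B(t)\big|^q=0 .
\end{align*}
\end{thm}

\subsection{The critical case}
Let $n=2+2\alpha$, so that $(n,\alpha)$ is $(3,\ff12)$ or $(4,1)$. Let $\K$ be the space of smooth functions on $\R^n\setminus\{0\}$ that are homogeneous of degree $1-n$, with the form
$$(w,w')=\int_{\mathbb S^{n-1}}w\,(\Phi_\alpha*w').$$
This form is symmetric and non-negative (Lemma \ref{LH}). We extend it to $\K^n$ by summing over components. Let $\K_\gr,\K_\sol\subset\K^n$ consist of the fields $\nn a$ and $\dv S$, respectively. Here the function $a$ and the skew-symmetric matrix $S$ are smooth on $\R^n\setminus\{0\}$ and homogeneous of degree $2-n$. Put $w_0=\nn\Phi_1\in\K_\gr$.

Let $\beta$ be a cylindrical Brownian motion, $\E\beta_s(w)\beta_{s'}(w')=(s\wedge s')(w,w')$, acting on $\K^n$ componentwise. For $I=[s,s']$ write $\beta(I,w)=\beta_{s'}(w)-\beta_s(w)$. Consider the elementary stochastic integrals
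\begin{equation}\label{N}N=\sum_{k=1}^mF_k\,\beta(I_k,w_k),\qquad I_k=[s_k,s_k']\subset(0,1),\end{equation}
where $F_k$ is a $C_b^\infty$ function of finitely many variables $\beta(J,w)$, with $w\in\K$ and closed intervals $J\subset(0,s_k)$. Let $\N_\sol$, respectively $\N_\gr$, be the space of such $N$ with all $w_k$ in $\K_\sol$, respectively $\K_\gr$. Define
\begin{equation}\label{C2}\bc=\bc_{n,\alpha,p}=\inf_{N\in\N_\sol}\big(\E|\beta_1(w_0)+N|^p\big)^{1/p}.\end{equation}

\begin{thm}\label{T2} Let $n=2+2\alpha$. Then $\bc\in(0,\infty)$, $\bc_{4,1,2}^2=1/(8\pi^2)$, $\bc_{3,1/2,2}^2=1/(2\pi^2)$, and
$$\lim_{t\to\infty}\sup_{\nu\in\PP}\E^\nu\Big|\sqrt{t/\log t}\;\W_p(\mu_t^B,\mu)-\bc\,\mu(\e^{-pV/2})^{1/p}\Big|^q=0 .$$
\end{thm}

\subsection{The supercritical case}
Let $d=n-2\alpha>2$. For $\theta>0$, let $\Q_\theta$ be the law of the random Radon measure $\omega$ on $\R^n$ determined by
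\begin{equation}\label{LT}\log\Q_\theta[\e^{\omega(h)}]=\theta\sum_{k\ge0}\int_{\R^n}h\,(\Phi_\alpha h)^k1\,\d z,\qquad(\Phi_\alpha h)f:=\Phi_\alpha*(hf),\end{equation}
for sufficiently small multiples $h$ of any function in $C_c(\R^n)$. This is the occupation measure of the interlacements of the process generated by $-(-\Delta)^\alpha$; see \cite{Sz,Ro}. Its existence also follows from Lemma \ref{LI}.

Put $\Q=\Q_1$ and $\tau_y\omega=\omega(y+\cdot)$. Call a probability kernel $m(\omega,\d v)$ on $\R^n$ \emph{admissible} if it transports Lebesgue measure to $\omega$:
\begin{equation}\label{AD}\int_{\R^n}\d y\int m(\tau_y\omega,\d v)\,\delta_{y+v}=\omega\qquad\Q\text{-a.s.}\end{equation}
Define
\begin{equation}\label{C3}\bc=\bc_{n,\alpha,p}=\inf_{m\text{ admissible}}\Big(\int\Q(\d\omega)\int|v|^p\,m(\omega,\d v)\Big)^{1/p}.\end{equation}

\begin{thm}\label{T3} Let $d=n-2\alpha>2$. Then $\bc\in(0,\infty)$ and
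$$\lim_{t\to\infty}\sup_{\nu\in\PP}\E^\nu\Big|t^{1/d}\,\W_p(\mu_t^B,\mu)-\bc\,\mu(\e^{-pV/d})^{1/p}\Big|^q=0 .$$
\end{thm}

\section{Proof of Theorem \ref{T1}}

From now on we write $\mu_t$ for $\mu_t^B$. If $n\ge2+2\alpha$, let $d=n-2\alpha$. Otherwise fix $d\in((n-2\alpha)^+,\,n\wedge2)$. For $t\ge2$ put
$$\ell=t^{-1/d},\qquad \gamma=\begin{cases}t^{-1/2},&d<2,\\ \ell\sqrt{\log t},&d=2,\\ \ell,&d>2.\end{cases}$$
It suffices to prove each limit along an arbitrary sequence $t\to\infty$ with arbitrary initial distributions $\nu_t$. We may pass to subsequences, so we assume that $\nu_t\to\nu_*$ weakly. We write $\P=\P^{\nu_t}$, $\|\cdot\|_{L^q}$ for the norm of $L^q(\P)$, and $o_\P(1)$ for terms that tend to zero in probability. Constants $C$ do not depend on $t$ or on the initial distribution.

Let $\rho_x=\rho(x,\cdot)$. Fix an open set $O\subset M\setminus\partial M$ of full measure that carries a smooth orthonormal frame. For $x\in O$, let $z_x$ be the normal coordinates at $x$ defined by this frame.

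\subsection{Some lemmas}
Let $p_s,\hat p_s$ be the heat kernels of $L,\hat L$ with respect to $\mu$, and let $\hat P_s$ be the semigroup of $\hat L$. We use the classical bounds
\begin{equation}\label{H1}\begin{aligned}
p_s(x,y)+\hat p_s(x,y)+\sqrt s\,|\nn_x\hat p_s(x,y)|&\le Cs^{-n/2}\e^{-\rho(x,y)^2/(Cs)},&&s\le1,\\
|p_s(x,y)-1|+|\nn_x\hat p_s(x,y)|&\le C\e^{-s/C},&&s\ge1.
\end{aligned}\end{equation}
See \cite{Da} and \cite[Lemma 3.1]{W}. The gradient bound follows from that for $\hat p_s$ and from $|\nn\hat P_sf|^2\le Cs^{-1}\hat P_sf^2$, which holds without convexity. We also use the interior parametrix asymptotics \cite{Fr}: as $\vv\to0$,
\begin{equation}\label{H2}\vv^n\e^{V(x)}p_{\vv^2s}\big(z_x^{-1}(\vv z),z_x^{-1}(\vv z')\big)\to(4\pi s)^{-n/2}\e^{-|z-z'|^2/(4s)},\end{equation}
locally uniformly in $(x,s,z,z')\in O\times(0,\infty)\times\R^{2n}$. The same holds for $\hat p$, also after one derivative in $z$.

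Let $U(\d s)=\int_0^\infty\P(S_t^B\in\d s)\d t$. The operator $Gf=\int_0^\infty(P_t^Bf-\mu(f))\d t$ has kernel $G(x,y)=\int(p_s(x,y)-1)U(\d s)$.

\begin{lem}\label{LG} We have $|G(x,y)|\le C_0\rho(x,y)^{-d}$. If $d\ge2$, then $G(y,y')\rho(y,y')^d\to A_\alpha\e^{-V(x)}$ as $y\ne y'$ both tend to $x\in O$.
\end{lem}
\begin{proof} The Laplace transform of $U$ is $1/B$. Hence $\int\e^{-s/C}U(\d s)<\infty$, and $U([0,s])\le\e/B(1/s)\le Cs^{(n-d)/2}$ for $s\le1$. Summing \eqref{H1} over dyadic intervals in $s$ gives the bound.

By \eqref{B} and the continuity theorem for Laplace transforms, $\vv^{-2\alpha}U(\vv^2\d s)$ converges vaguely to $s^{\alpha-1}\d s/\Gamma(\alpha)$. Take $\vv=\rho(y,y')$ and apply \eqref{H2} on compact sets of $s$. The same dyadic sum controls the remaining $s$.
\end{proof}

For a bounded function $g$, let
$$\bb(g)=C_0\sup_x\mu(\rho_x^{-d}|g|),\qquad \ba(g)=C_0\int|g(x)|\,\mu(\rho_x^{-d}|g|)\,\mu(\d x).$$
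All our probabilistic estimates come from the following Feynman--Kac identity.

\begin{lem}\label{LF}
\begin{enumerate}
\item[$(1)$] Let $\bb(h)\le\ff14$, $\varphi=\sum_{k\ge0}(Gh)^k1$ and $\Lambda=\mu(h\varphi)$, where $(Gh)f=G(hf)$. Then $\|\varphi-1\|_\infty\le\ff43\bb(h)\le\ff13$, and for all $\nu\in\PP$,
\begin{equation}\label{FK}\E^\nu\Big[\varphi(X_t^B)\exp\int_0^t(h-\Lambda/\varphi)(X_s^B)\d s\Big]=\nu(\varphi).\end{equation}
In particular $\E^\nu\e^{t\mu_t(h)}\le2\e^{3t|\Lambda|/2}$.
\item[$(2)$] $\|(\mu_t-\mu)(g)\|_{L^q}\le C\big(\sqrt{\ba(g)/t}+\bb(g)/t\big)$.
\item[$(3)$] If $\bb(g_t)\to0$, $t\ba(g_t)=O(1)$ and $2t\mu(g_tGg_t)\to\sigma^2$, then $t(\mu_t-\mu)(g_t)\to N(0,\sigma^2)$ in law.
\end{enumerate}
\end{lem}
\begin{proof} (1) The series is dominated by a geometric one, and $\varphi=1+G(h\varphi)$ is continuous. By the Markov property, $\varphi(X_t^B)+\int_0^t(h\varphi-\Lambda)(X_s^B)\d s$ is a martingale. By the product rule, so is the process in \eqref{FK}.

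(2) Since $\rho$ is bounded and $d<n$, centering $g$ increases $\ba$ and $\bb$ by at most a constant factor. If $\mu(h)=0$, then $\Lambda=\mu(hG(h\varphi))$, so
$$|\Lambda|\le\tfrac43\ba(h),\qquad|\Lambda-\mu(hGh)|\le\tfrac43\ba(h)\bb(h).$$
Take $h=\pm(g-\mu(g))/\{C(\sqrt{t\ba(g)}+\bb(g))\}$. Then (1) gives a bounded exponential moment.

(3) Take $h=\lambda(g_t-\mu(g_t))$ with $\lambda\in\R$. Then $\varphi\to1$ uniformly. Since $G1=0$ and $\mu G=0$, we have $t\Lambda\to\lambda^2\sigma^2/2$. So \eqref{FK} gives $\E\e^{t\mu_t(h)}\to\e^{\lambda^2\sigma^2/2}$.
\end{proof}

\begin{lem}\label{LK} The following bounds hold uniformly in $x\in M$.
\begin{enumerate}
\item[$(1)$] If $\|g\|_1\le1$ and $\|g\|_\infty\le r^{-n}$, then $\|(\mu_t-\mu)(g)\|_{L^q}\le C\{(tr^d)^{-1/2}+(tr^d)^{-1}\}$.
\item[$(2)$] If $d>2$, $r\in[\ell,1]$ and $|g|\le(r+\rho_x)^{1-n}$, then $\|(\mu_t-\mu)(g)\|_{L^q}\le C\ell\,(r/\ell)^{1-d/2}$.
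\item[$(3)$] If $d=2$ and $|g|\le(\ell+\rho_x)^{1-n}$, then $\bb(g)\le C/\ell$ and $\ba(g)\le C\mu(g^2\rho_x^{n-2})\le C\log t$. Hence
$$\|(\mu_t-\mu)(g)\|_{L^q}\le C\ell\big(1+\mu(g^2\rho_x^{n-2})\big)^{1/2}.$$
\end{enumerate}
\end{lem}
\begin{proof} In (1), splitting the integral at distance $r$ gives $\ba(g)\le\bb(g)\le Cr^{-d}$. For (2), cut $g$ into pieces on dyadic annuli of radii $r_k=2^kr$. By (1), the $k$-th piece contributes at most $Cr_k(tr_k^d)^{-1/2}$, and these terms form a geometric series. The same decomposition bounds $\bb(g)$ in (3). Finally,
\begin{gather*}
2|g(y)g(y')|\le g(y)^2\ff{\rho_x(y)^{n-1}}{\rho_x(y')^{n-1}}+g(y')^2\ff{\rho_x(y')^{n-1}}{\rho_x(y)^{n-1}},\\
\mu(\rho_y^{-2}\rho_x^{1-n})\le C\rho_x(y)^{-1},
\end{gather*}
and these give the bound on $\ba(g)$.
\end{proof}

Let $[f]_\kappa$ denote the $\kappa$-H\"older seminorm. The first part of the next lemma is essentially in \cite{Le}.

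\begin{lem}\label{LT1} For bounded $f_0,f_1\ge0$ with $\mu(f_0)=\mu(f_1)$,
\begin{align}
\W_p(f_0\mu,f_1\mu)&\le\big(\inf(f_0\wedge f_1)\big)^{-1/p'}\|f_1-f_0\|_{-1,p},\label{W1}\\
\W_p(f_0\mu,f_1\mu)&\le p\,(\inf f_0)^{-1/p'}\|f_1-f_0\|_{-1,p}.\label{W2}
\end{align}
If $0<\kappa\le1\wedge(p-1)$, $u\in C^1(M)$ and $\nu\in\PP$, then
\begin{equation}\label{W3}(\nu-\mu)(u)\le\|\nn u\|_{p'}\W_p(\nu,\mu)+\big[|\nn u|\big]_\kappa\W_p(\nu,\mu)^{1+\kappa}.\end{equation}
\end{lem}
\begin{proof} For $p=1$ we have $\W_1=\|\cdot\|_{-1,1}$ by duality. Let $p>1$, $f_s=(1-s)f_0+sf_1$ and $c=\inf(f_0\wedge f_1)$. For Lipschitz $u$, the Hopf--Lax function $u_s(x)=\inf_y\{u(y)+\rho(x,y)^p/(ps^{p-1})\}$ satisfies $\partial_su_s\le-|\nn u_s|^{p'}/p'$ a.e.; see \cite{V}. Therefore
$$\ff{\d}{\d s}\mu(f_su_s)\le\|f_1-f_0\|_{-1,p}\|\nn u_s\|_{p'}-\ff c{p'}\|\nn u_s\|_{p'}^{p'}\le\ff{c^{1-p}}p\|f_1-f_0\|_{-1,p}^p .$$
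Kantorovich duality gives \eqref{W1}. Summing \eqref{W1} along the segment $f_s\ge(1-s)\inf f_0$ gives \eqref{W2}, since $\int_0^1(1-s)^{-1/p'}\d s=p$.

Integration along a shortest path in $M$ gives
$$u(y)-u(x)\le|\nn u|(x)\rho(x,y)+\big[|\nn u|\big]_\kappa\rho(x,y)^{1+\kappa}.$$
Integrate this against an optimal coupling of $\mu$ and $\nu$, and apply H\"older's inequality, to get \eqref{W3}.
\end{proof}

Note that \eqref{W3} does not involve the curvature of $\partial M$. Now define the smoothed density and its flux:
$$f_r(x)=\mu_t(\hat p_{r^2}(x,\cdot)),\qquad j_r(x)=(\mu_t-\mu)\Big(\int_{r^2}^\infty\nn_x\hat p_s(x,\cdot)\d s\Big).$$
Then $j_r=\nn(-\hat L)^{-1}(f_r-1)$, so
\begin{equation}\label{FL}\mu((f_r-1)u)=\mu(\<j_r,\nn u\>)\quad\text{for Lipschitz }u .\end{equation}

\begin{prp}\label{P} We have $\W_p(\mu_t,f_\ell\mu)\le C\ell$ and
\begin{equation}\label{AP}\sup_x\|j_\ell(x)\|_{L^q}+\|\W_p(\mu_t,\mu)\|_{L^q}\le C\gamma .\end{equation}
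If $d\le2$, then $\W_p(\mu_t,\mu)\le\|f_\ell-1\|_{-1,p}+\gamma\,o_\P(1)$.
\end{prp}
\begin{proof} The first bound follows from \eqref{H1} and the coupling $\mu_t(\d x)\hat p_{\ell^2}(x,y)\mu(\d y)$.

If $d\ge2$, the kernel defining $j_\ell(x)$ is at most $C(\ell+\rho_x)^{1-n}$. For $r\in[\ell,1]$, that of $j_\ell(x)-j_r(x)$ is at most $C(\ell+\rho_x)^{1-n}(1+\rho_x/r)^{-1}$. So Lemma \ref{LK}(2),(3) apply. If $d<2$, we apply Lemma \ref{LK}(1) to $\sqrt s\,\nn_x\hat p_s(x,\cdot)$ and integrate in $s$. In all cases we obtain the bound on $j_\ell$ in \eqref{AP}, and also
\begin{equation}\label{BD}\sup_x\|j_\ell(x)-j_r(x)\|_{L^q}\le Ct^{-1/2}\begin{cases}r^{1-d/2},&d<2,\\ \sqrt{1+\log(r/\ell)},&d=2.\end{cases}\end{equation}
By \eqref{W2} and \eqref{FL}, $\W_p(\mu_t,\mu)\le C\ell+p\|j_\ell\|_p$. This completes \eqref{AP}.

Let $d\le2$ and $r=\ell^{1-\delta}$ with $\delta\in(0,1)$. By \eqref{H1} and Lemma \ref{LK}(1),
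$$\E\|f_r-1\|_\infty\le Cr^{-n/q}\E\|f_{r/2}-1\|_q\le Cr^{-n/q}t^{-\delta/2},$$
which tends to zero for large $q$. Apply \eqref{W2} to $(f_r,f_\ell)$ and \eqref{W1} to $(1,f_r)$:
$$\W_p(\mu_t,\mu)\le C\ell+(1+o_\P(1))\big\{\|f_\ell-1\|_{-1,p}+(p+1)\|j_\ell-j_r\|_p\big\}.$$
Here $\ell=o(\gamma)$, and \eqref{BD} gives $\limsup\gamma^{-1}\E\|j_\ell-j_r\|_p\le C\sqrt\delta$. Let $\delta\to0$.
\end{proof}

By \eqref{AP}, all powers of $\W_p(\mu_t,\mu)/\gamma$ are uniformly integrable. So for this quantity we need only prove convergence in law or in probability.

\subsection{Proof of Theorem \ref{T1}}
(a) Let $\xi_t=\sqrt t(f_\ell-1)$. For fixed $r$, Lemma \ref{LK}(1) bounds $\sqrt t\,\E\|f_{r/2}-1\|_2$. Since $\hat P_{3r^2/4}$ is compact from $L^2(\mu)$ to $C(M)$, the laws of $\sqrt t(f_r-1)$ are tight in $E_p$. By \eqref{BD},
$$\E\|\xi_t-\sqrt t(f_r-1)\|_{-1,p}\le Cr^{1-d/2},$$
so the laws of $\xi_t$ are tight too.

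For Lipschitz $u$ with $\mu(u)=0$, Lemma \ref{LF}(3) with $g_t=t^{-1/2}\hat P_{\ell^2}u$ gives $\xi_t(u)\to N(0,2{\bf V}_B(u))$. Hence $\xi_t\to\xi_\infty$ in law in $E_p$. The limit is nonzero: $\|P_s^B-\mu\|_{2\to2}\le\e^{-sB(\lambda_1)}$ implies ${\bf V}_B(u)\ge B(\lambda_1)\|Gu\|_2^2>0$ for $u\ne0$.

(b) We claim that
\begin{equation}\label{LIN}\sqrt t\,\W_p(\mu_t,\mu)=\|\xi_t\|_{-1,p}+o_\P(1).\end{equation}
The upper bound is Proposition \ref{P}, and the lower bound for $p=1$ follows from duality. For $p>1$, choose smooth $u_i$ with $\|\nn u_i\|_{p'}\le1$ such that $\|\xi\|_{-1,p}=\sup_i\xi(u_i)$ on $E_p$. For fixed $m$, \eqref{W3} and Proposition \ref{P} give
$$\max_{i\le m}\xi_t(u_i)\le\sqrt t\,\W_p(\mu_t,\mu)+o_\P(1).$$
By (a), $\|\xi_t\|_{-1,p}-\max_{i\le m}\xi_t(u_i)$ tends to zero in probability as $t\to\infty$ and then $m\to\infty$. This proves \eqref{LIN}, and with it the convergence in law and of moments.

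(c) By the spectral expansion,
$$\Xi^B(t)-\|\xi_t\|_{-1,2}^2=2\int_0^{\ell^2}t\|f_{\sqrt s}-1\|_2^2\,\d s .$$
Moreover,
$$t\|f_{\sqrt s}-1\|_2^2\le\ff2t\int_0^t\d a\int_a^{a+t}\hat p_{2s}(X_a^B,X_b^B)\,\d b .$$
Use the Markov property at time $a$ and Lemma \ref{LK}(1), which is uniform in the starting point. The inner integral then has $L^q$ norm at most $C(t+s^{-d/2})$, and this is at most $Cs^{-d/2}$ for $s\le\ell^2$. Thus the difference above is $O(\ell^{2-d})$ in every $L^q$. Together with \eqref{LIN} and \eqref{AP}, this finishes the proof. \qed

\section{Proof of Theorem \ref{T2}}

Here $d=2$ and $\ell=t^{-1/2}$. Fix a smooth decreasing function $\zeta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $I=[s,s']\subset(0,1)$, put
$$\zeta_I(z)=\zeta(|z|/\ell^s)-\zeta(|z|/\ell^{s'}).$$
This function is supported in $\{\ell^{s'}\le|z|\le2\ell^s\}$.

\subsection{Some lemmas}
\begin{lem}\label{LH}
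\begin{enumerate}
\item[$(1)$] The form $(\cdot,\cdot)$ is symmetric and non-negative. Moreover $\K^n=\K_\gr+\K_\sol$, and the two summands are orthogonal.
\item[$(2)$] $\bc\in(0,\infty)$, and $\bc$ has the stated values for $p=2$.
\item[$(3)$] There is a random vector $\Theta$ with $\|\Theta\|_{L^{p'}}\le1$ and $\E\<\beta_1(w_0),\Theta\>=\bc$ which is a limit of elements of $\N_\gr$, in $L^{p'}$ if $p>1$ and in $L^2$ if $p=1$.
\end{enumerate}
\end{lem}
\begin{proof} (1) Write $z=\ell^s\vartheta$ with $|\vartheta|=1$. Homogeneity and dominated convergence give
\begin{equation}\label{CV}\lim_{t\to\infty}\ff2{\log t}\int_{\R^n}\zeta_Iw\;\Phi_\alpha*(\zeta_{I'}w')\,\d z=|I\cap I'|\,(w,w').\end{equation}
Symmetry and non-negativity follow, since $\Phi_\alpha$ is positive definite.

For $w\in\K^n$, the convolutions $\psi_{ij}=\partial_i\Phi_1*w_j$ converge, are smooth off the origin, and have degree $2-n$. With $a=-\sum_i\psi_{ii}$ and $S_{ij}=\psi_{ij}-\psi_{ji}$, the identity $-\Delta\Phi_1=\delta_0$ gives $w=\nn a+\dv S$.

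For any $a$ and $S$ as in Section 2.3, the field $\Psi=\Phi_\alpha*\dv S$ is divergence-free of degree $-1$. So $\<\nn a,\Psi\>=\dv(a\Psi)$, and $a\Psi$ has the same flux through all spheres centered at $0$. Integrating over an annulus gives $(\nn a,\dv S)=0$.

(2) Let $T$ be the minimum of $1$ and the exit time of $\beta_s(w_0)$ from the unit ball. By (1), $\beta_T(w_0)$ is orthogonal to $\N_\sol$. So $\bc\ge\E\<\beta_T(w_0),\beta_1(w_0)\>=(w_0,w_0)\E T$. Orthogonality also gives $\bc^2=(w_0,w_0)$ when $p=2$.

The field $\Phi_\alpha*w_0$ is radial of degree $-1$ with divergence $-\Phi_\alpha$, so it equals $-A_\alpha z/((n-2)|z|^2)$. Hence $(w_0,w_0)=A_\alpha/(n-2)>0$. Finally, $A_\alpha=1/(4\pi^2)$ for $n=4$ and $A_\alpha=1/(2\pi^2)$ for $n=3$.

(3) By the Hahn--Banach theorem, there is a $\beta$-measurable $\Theta$ orthogonal to $\N_\sol$, with $\|\Theta\|_{L^{p'}}\le1$ and $\E\<\beta_1(w_0),\Theta\>=\bc$. These properties survive replacing $\Theta$ by $\ff12(\Theta(\beta)-\Theta(-\beta))$, so we may assume $\E\Theta=0$.

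Let $r=p'$ if $p>1$, and $r=2$ if $p=1$. By It\^o's representation theorem and the Burkholder--Davis--Gundy inequality, $\Theta=\int_0^1\vartheta_s\d\beta_s$. Here $\vartheta$ is predictable, takes values in the Hilbert completion of $\K^n$, and satisfies $\E(\int_0^1(\vartheta_s,\vartheta_s)\d s)^{r/2}<\infty$. Orthogonality to $\N_\sol$ means that $\vartheta_s\perp\K_\sol$ a.e. By (1), $\vartheta_s$ lies in the closure of $\K_\gr$. The elementary integrands of \eqref{N} with $w_k\in\K_\gr$ are dense among such processes. A second use of the Burkholder--Davis--Gundy inequality gives the approximation.
\end{proof}

For $x\in O$ and a kernel $k$ supported near the origin, define
$$(k\star\xi)(x)=\gamma^{-1}\e^{-V(x)/2}(\mu_t-\mu)\big(k(-z_x(\cdot))\big).$$
Put
$$Y(I,w)=(\zeta_Iw)\star\xi,\qquad Y^0=\gamma^{-1}\e^{V/2}j_\ell ,$$
where tangent vectors are identified with elements of $\R^n$ through the frame.

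\begin{lem}\label{LL} Let ${\bf Y}(x)$ be a finite list formed from $Y^0(x)$ and variables $Y(I,w)(x)$. Let $\boldsymbol\beta$ be the corresponding list formed from $\beta_1(w_0)$ and $\beta(I,w)$. Let $\Psi(x,{\bf y})$ be continuous, compactly supported in $x\in O$, and of polynomial growth in ${\bf y}$ uniformly in $x$. Then
$$\int\Psi(x,{\bf Y}(x))\mu(\d x)\to\int\E\Psi(x,\boldsymbol\beta)\mu(\d x)\quad\text{in }L^2 .$$
\end{lem}
\begin{proof} Each entry of ${\bf Y}(x)$ is $\gamma^{-1}(\mu_t-\mu)(g)$ with $|g|\le C(\ell+\rho_x)^{1-n}$. By Lemma \ref{LK}(3), its moments are bounded locally uniformly in $x$. Also $\bb(g/(t\gamma))\to0$ and $t\ba(g/(t\gamma))=O(1)$. So Lemma \ref{LF}(3) applies to linear combinations, with covariances given by the limit of
$$\{\mu(gGg')+\mu(g'Gg)\}/\log t .$$

For $Y(I,w)(x)$ and $Y(I',w')(x)$ the supports shrink to $x$. By Lemma \ref{LG} and \eqref{CV}, the limit is $|I\cap I'|(w,w')$; the relative error $o(1)$ in $G$ is harmless because $\ba(|g|+|g'|)\le C\log t$. For kernels based at distinct points of $O$, the numerator is bounded, so the limit is zero.

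By \eqref{H1} and \eqref{H2}, uniformly for $\ell^{1-\delta}\le\rho_x(y)\le2\ell^\delta$,
$$\e^{V(x)}\int_{\ell^2}^\infty\nn_x\hat p_s(x,y)\d s=w_0(-z_x(y))+o(\rho_x(y)^{1-n}).$$
Lemma \ref{LK}(3) then gives
$$\limsup_{t\to\infty}\|Y^0(x)-Y([\delta,1-\delta],w_0)(x)\|_{L^2}\le C\sqrt\delta .$$
Letting $\delta\to0$, we see that for $x\ne x'$ the pair $({\bf Y}(x),{\bf Y}(x'))$ converges in law to two independent copies of $\boldsymbol\beta$. By dominated convergence, the first two moments of the integral converge to those of the stated constant.
\end{proof}

For $N$ as in \eqref{N}, let $\tilde N(x)$ and $\tilde F_k(x)$ be obtained by replacing every $\beta(I,w)$ by $Y(I,w)(x)$.

\begin{lem}\label{LS} Let $\psi\in C_c^2(O)$.
\begin{enumerate}
\item[$(1)$] If $N\in\N_\sol$, there are random vector fields $\sigma$ such that $\mu(\<\sigma,\nn u\>)=0$ for all Lipschitz $u$, and $\|\sigma-\psi\tilde N\|_q=o_\P(1)$ for all $q$.
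\item[$(2)$] If $N\in\N_\gr$, there are random $u\in C^2(M)$, supported in ${\rm supp}\,\psi$, such that for all $q$ and all $\kappa\in(0,1)$,
$$\|\nn u-\psi\tilde N\|_q+\|u\|_\infty+\gamma^\kappa\big[|\nn u|\big]_\kappa=o_\P(1).$$
\end{enumerate}
\end{lem}
\begin{proof} In this proof, $O(\cdot)$ and $o(\cdot)$ are meant in every $L^q(\P)$, uniformly on ${\rm supp}\,\psi$. Let $a$ be smooth and homogeneous of degree $2-n$, let $I=[s,s']$, and put $H=(\zeta_Ia)\star\xi$. The derivative of $-z_x(y)$ with respect to $x$, in the frame, is the identity up to an error bounded by $C|z_x(y)|$. So Lemma \ref{LK}(3) gives
\begin{equation}\label{SC}\begin{gathered}H=O(\ell^s),\qquad\nn H=Y(I,\nn a)+o(1),\qquad\nn^2H=O(\ell^{-s'}),\\
\nn^iY(I,w)=O(\ell^{-is'}),\qquad i=0,1,2.\end{gathered}\end{equation}
In the second estimate, the term $a\nn\zeta_I$ is negligible because it occupies only two dyadic scales.

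The intervals entering $F_k$ lie strictly to the left of $s_k$. Hence $\nn^i\tilde F_k=O(\ell^{-is_k''})$ for $i=1,2$ and some $s_k''<s_k$. Thus, if $H$ is built on $I_k$,
\begin{equation}\label{PR}\nn(\psi\tilde F_kH)=\psi\tilde F_kY(I_k,\nn a)+o(1),\qquad\nn^2(\psi\tilde F_kH)=O(\ell^{-s_k'}).\end{equation}

(1) Write $w_k=\dv S_k$. Define a skew-symmetric tensor and its weighted divergence by
$$\Sigma=\psi\sum_k\tilde F_k\cdot(\zeta_{I_k}S_k)\star\xi,\qquad\sigma=\e^{-V}\dv(\e^V\Sigma).$$
By \eqref{SC} and \eqref{PR}, $\sigma=\psi\tilde N+o(1)$. For smooth $u$ we have $\mu(\<\sigma,\nn u\>)=-\mu(\<\Sigma,\nn^2u\>)=0$. This extends to Lipschitz $u$ by approximation.

(2) Write $w_k=\nn a_k$, and put $u=\psi\sum_k\tilde F_k\cdot(\zeta_{I_k}a_k)\star\xi$. Then $u=O(\ell^{\min s_k})$, $\nn u=\psi\tilde N+o(1)$ and $\nn^2u=O(\ell^{-s_*})$, where $s_*=\max s_k'<1$. For large $q$, the Gagliardo--Nirenberg inequalities give
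$$\|u\|_\infty\le C\|u\|_q^{1-\ff nq}\|u\|_{W^{1,q}}^{\ff nq},\qquad\big[|\nn u|\big]_\kappa\le C\|u\|_{W^{1,q}}^{1-\kappa-\ff nq}\|u\|_{W^{2,q}}^{\kappa+\ff nq}.$$
Choose $q$ with $s_*(\kappa+n/q)<\kappa$, and recall that $\gamma=\ell\sqrt{\log t}$.
\end{proof}

For $p=1$ we need a version of M\"uller's sharp Lipschitz truncation \cite{Mu}.

\begin{lem}\label{LM} Let $K\subset O$ be compact and $\vv>0$. There are $r_0,C'>0$ with the following property. Every $u\in C^1(M)$ supported in $K$ with $\|u\|_\infty\le r_0$ agrees with a $(1+\vv)$-Lipschitz function outside a set of measure at most $C'\mu((|\nn u|-1)^+)$.
\end{lem}
\begin{proof} Let $g^*$ be the Hardy--Littlewood maximal function of $(|\nn u|-1)^+$. Take $x,y\in\{g^*\le\vv^{n+1}\}$ and put $r=\rho(x,y)$. If $r\ge2r_0$ or $x,y\notin K$, then $|u(x)-u(y)|\le r$.

Otherwise, for small $r_0$, the ball of radius $3r$ about $x$ lies in a $(1+\vv)$-bi-Lipschitz chart. Let $\bar u$ be the average of $u$ over Euclidean balls of radius $\vv r$. Summing the Poincar\'e inequality over dyadic balls gives $|u-\bar u|\le C\vv r$ at $x$ and at $y$. On the segment joining these points,
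$$|\nn\bar u|\le(1+\vv)(1+C\vv^{-n}g^*(x))\le1+C\vv .$$
So $u$ is $(1+C\vv)$-Lipschitz on $\{g^*\le\vv^{n+1}\}$, with $C$ independent of $\vv$. Apply McShane's extension and the weak $(1,1)$ inequality, and rename $\vv$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Let $\eta\in C_c^\infty(O)$ with $0\le\eta\le1$.

(a) \emph{Upper bound.} Take $N\in\N_\sol$, and let $\sigma$ be given by Lemma \ref{LS}(1) with $\psi=\eta\e^{-V/2}$. By \eqref{FL},
\begin{align*}
\gamma^{-1}\|f_\ell-1\|_{-1,p}&\le\|\gamma^{-1}j_\ell+\sigma\|_p\\
&\le\|\eta\e^{-V/2}(Y^0+\tilde N)\|_p+\gamma^{-1}\|(1-\eta)j_\ell\|_p+o_\P(1).
\end{align*}
By Lemma \ref{LL}, the first term tends to $\mu(\eta^p\e^{-pV/2})^{1/p}\|\beta_1(w_0)+N\|_{L^p}$. By \eqref{AP}, the second has expectation at most $C\|1-\eta\|_p$. Let $\eta\uparrow1_O$ and optimize in $N$. Proposition \ref{P} then yields
$$\gamma^{-1}\W_p(\mu_t,\mu)\le\bc\,\mu(\e^{-pV/2})^{1/p}+o_\P(1).$$

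(b) \emph{Lower bound for $p>1$.} Put $W=\gamma^{-1}\W_p(f_\ell\mu,\mu)$. By Proposition \ref{P}, it is tight and differs from $\gamma^{-1}\W_p(\mu_t,\mu)$ by $o(1)$. Take $N\in\N_\gr$, and let $u$ be given by Lemma \ref{LS}(2) with $\psi=\eta\e^{-(p-1)V/2}$. By Lemma \ref{LL},
\begin{equation}\label{PA}\gamma^{-1}\mu(\<j_\ell,\nn u\>)=\mu(\eta\e^{-pV/2})\,\E\<\beta_1(w_0),N\>+o_\P(1),\end{equation}
and $\|\nn u\|_{p'}\le\mu(\e^{-pV/2})^{1/p'}\|N\|_{L^{p'}}+o_\P(1)$. Now \eqref{FL} and \eqref{W3} with $\kappa=\ff12\wedge(p-1)$ give
$$\mu(\eta\e^{-pV/2})\,\E\<\beta_1(w_0),N\>\le\mu(\e^{-pV/2})^{1/p'}\|N\|_{L^{p'}}W+o_\P(1).$$
Let $N\to\Theta$ as in Lemma \ref{LH}(3), and let $\eta\uparrow1_O$. We obtain $W\ge\bc\,\mu(\e^{-pV/2})^{1/p}-o_\P(1)$.

(c) \emph{Lower bound for $p=1$.} Fix $\eta$ and $\vv$, and let $C'$ be given by Lemma \ref{LM} with $K={\rm supp}\,\eta$. For $\delta\in(0,1)$, choose $N\in\N_\gr$ with $\|N-\Theta\|_{L^2}\le\delta$, and take $u$ as in (b). Since $|\Theta|\le1$, Lemma \ref{LL} gives
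$$\mu((|\nn u|-1)^+)\le\delta+o_\P(1),\qquad\|\nn u\|_2\le2+o_\P(1).$$
With probability tending to one, there is therefore a $(1+\vv)$-Lipschitz function $u'$ that equals $u$ outside a set of measure at most $2C'\delta$. The gradients of $u$ and $u'$ agree a.e.\ where $u=u'$. By \eqref{FL} and H\"older's inequality,
$$(1+\vv)W\ge\gamma^{-1}\mu(\<j_\ell,\nn u'\>)\ge\gamma^{-1}\mu(\<j_\ell,\nn u\>)-C(C'\delta)^{1/4}\gamma^{-1}\|j_\ell\|_4 .$$
Apply \eqref{PA} and \eqref{AP}. Let $\delta\to0$, then $\vv\to0$ and $\eta\uparrow1_O$. This gives the same lower bound as in (b), and completes the proof. \qed

\section{Proof of Theorem \ref{T3}}

Here $d>2$ and $\gamma=\ell$. For $x\in O$, put $\theta(x)=\e^{V(x)}$ and define the rescaled empirical measure
$$\omega_t^x(h)=\ell^{-n}\mu_t\big(h(z_x/\ell)\big),\qquad h\in C_c(\R^n).$$
Here $\mu_t$ is restricted to a normal ball about $x$, whose radius is locally bounded below. Radon measures carry the vague topology. By Lemma \ref{LK}(1), for each $R$,
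\begin{equation}\label{MB}\sup_{t\ge2,\,x\in M}\big\|\ell^{-n}\mu_t(\rho_x\le R\ell)\big\|_{L^q}<\infty .\end{equation}

\subsection{Some lemmas}
\begin{lem}\label{LI} If $x\ne x'$ in $O$ are not atoms of $\nu_*$, then $(\omega_t^x,\omega_t^{x'})$ converges in law to $\Q_{\theta(x)}\otimes\Q_{\theta(x')}$.
\end{lem}
\begin{proof} Let $h,h'\in C_c(\R^n)$, and put $h_t=\ell^{-2\alpha}\{h(z_x/\ell)+h'(z_{x'}/\ell)\}$. Since $t\ell^{-2\alpha}=\ell^{-n}$, we have $t\mu_t(h_t)=\omega_t^x(h)+\omega_t^{x'}(h')$. Replacing $h,h'$ by small multiples, we may assume $\bb(h_t)\le\ff18$. Apply Lemma \ref{LF}(1) to $h_t$.

The $k$-th term of $t\Lambda=\sum_kt\mu(h_t(Gh_t)^k1)$ is at most $C8^{-k}$ in absolute value. Contributions involving both $x$ and $x'$ tend to zero, because $G$ is bounded between the two supports and $\mu(|h_t|)=O(1/t)$. For the others we rescale and use Lemma \ref{LG}. So $t\Lambda$ tends to the sum of the right sides of \eqref{LT} for $(\theta(x),h)$ and $(\theta(x'),h')$.

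Next,
$$|\varphi-1|\le C(1+\rho_x/\ell)^{-d}+C(1+\rho_{x'}/\ell)^{-d},$$
so $\nu_t(\varphi)\to1$. For $s\ge1$, the density of $X_s^B$ is at most $C\E[1+(S_1^B)^{-n/2}]$, which is finite by \eqref{B}. Hence $\varphi(X_t^B)\to1$ and $\mu_t(1/\varphi)\to1$ in probability, and both are bounded. Also, $\e^{t\mu_t(h_t)}$ is bounded in $L^2$, by Lemma \ref{LF}(1) applied to $2h_t$. So \eqref{FK} yields $\E\e^{t\mu_t(h_t)}-\e^{t\Lambda}\to0$.

The moment generating functions thus converge near the origin. Together with the tightness given by \eqref{MB}, this proves the lemma.
\end{proof}

Three properties follow from \eqref{LT}.
\begin{itemize}
\item $\Q$ is invariant under translations and under $z\mapsto-z$, and $\Q[\omega(h)]=\int h\,\d z$.
\item $\Q$ is mixing, hence ergodic, since the cross terms in \eqref{LT} vanish as two supports move apart.
\item If $\omega$ has law $\Q_\theta$ and $b=\theta^{1/d}$, then the image of $b^n\omega/\theta$ under $z\mapsto bz$ has law $\Q$. We call this the scaling property.
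\end{itemize}

Fix a radial probability density $\chi\in C_c^\infty(\{|z|<1\})$ with $\chi(0)>0$, and put $\chi_R=R^{-n}\chi(\cdot/R)$. Let $\upsilon_R$ be the uniform probability measure on $\{|z|\le2R\}$. For $\vv\in(0,1)$, define the Euclidean transport cost
$$T_R(\omega)=\W_p\big(\chi_R\omega+\vv\upsilon_R,\ \omega(\chi_R)\chi_R\,\d z+\vv\upsilon_R\big)^p .$$

\begin{lem}\label{LW} For every $\vv\in(0,1)$, $\ \limsup_{R\to\infty}\Q[T_R]\le\bc^p$.
\end{lem}
\begin{proof} Let $m$ be admissible with finite cost. In this proof, $\E$ denotes integration against $\Q(\d\omega)m(\omega,\d v)$. The kernel obtained by reflecting both $\omega$ and $v$ is admissible and has the same cost. Averaging the two kernels, we may assume that $\bar v(\omega)=\int v\,m(\omega,\d v)$ has mean zero.

(a) By \eqref{AD}, the measure $\chi_R(y+v)m(\tau_y\omega,\d v)\d y$ has image $\chi_R\omega$ under $(y,v)\mapsto y+v$. Where $|v|\le R$, move this mass from $y+v$ to $y$. It arrives with density $R^{-n}g(\cdot/R)$, where
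$$g(y)=\int_{|v|\le R}\chi(y+v/R)\,m(\tau_{Ry}\omega,\d v)$$
is supported in $D=\{|y|\le2\}$. Spread the remaining mass, $k=\omega(\chi_R)-\int g$, proportionally to $\chi_R$. By stationarity, the expected cost of this step is at most
$$\E|v|^p+(2R)^p\,\E1_{\{|v|>R\}}=\E|v|^p+o(1).$$

(b) After rescaling by $R$, it remains to transport $g+k\chi+\vv/|D|$ to $(k+\int g)\chi+\vv/|D|$. Apply \eqref{W1} on the ball $D$, and use the Poincar\'e inequality. In the original scale, the $\W_p$ distance of this step is at most
\begin{equation}\label{RE}C_\vv\sup_u\int_DR\,(g-\chi)\,u\,\d y,\end{equation}
where $u$ ranges over a fixed bounded subset of $W^{1,p'}(D)$, namely the functions with $\int u\chi=0$ and $\|\nn u\|_{L^{p'}(D)}\le1$.

By Jensen's inequality and stationarity,
\begin{align*}
&\E\int_D\big|R(g-\chi)(y)-\<\nn\chi(y),\bar v(\tau_{Ry}\omega)\>\big|^p\d y\\
&\qquad\le\int_D\E\big|R\{\chi(y+v/R)1_{\{|v|\le R\}}-\chi(y)\}-\<\nn\chi(y),v\>\big|^p\d y .
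\end{align*}
The right side tends to zero, since the integrand tends to zero and is at most $C|v|^p$.

For each continuous vector field $\Psi$ on $D$, the mean ergodic theorem gives
$$\int_D\<\Psi(y),\bar v(\tau_{Ry}\omega)\>\d y\to0\quad\text{in }L^p(\Q).$$
Moreover, $\E\int_D|\bar v(\tau_{Ry}\omega)|^p\d y$ is bounded in $R$. The fields $u\nn\chi$ form a relatively compact subset of $L^{p'}(D)$, and of $C(D)$ if $p=1$. Covering this set by finitely many small balls with continuous centers shows that \eqref{RE} tends to zero in $L^p(\Q)$.

The triangle inequality now gives $\limsup\Q[T_R]\le\E|v|^p$. Take the infimum over $m$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
Put $W=\ell^{-1}\W_p(\mu_t,\mu)$ and $c_*=\bc\,\mu(\e^{-pV/d})^{1/p}$.

(a) \emph{Lower bound in mean.} We show that $\liminf\E W^p\ge c_*^p$, working along a subsequence that attains the lower limit. Given the path, sample $({\sf y},{\sf x})$ from a measurably chosen optimal coupling of $(\mu,\mu_t)$. Let $v_t=z_{\sf y}({\sf x})/\ell$ if ${\sf x}$ lies in the normal ball about ${\sf y}$, and $v_t=0$ otherwise. By \eqref{AP}, the second case has probability tending to zero, and $\E|v_t|^p\le\E W^p\le C$.

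The point ${\sf y}$ has law $\mu$ and is independent of the path. By Lemma \ref{LI}, along a further subsequence, $({\sf y},\omega_t^{\sf y},v_t)$ converges in law to a triple $({\sf y},\omega,v)$. Given ${\sf y}=x$, the measure $\omega$ has law $\Q_{\theta(x)}$. Moreover $\E|v|^p\le\liminf\E W^p$.

Let $\eta\in C_c(O)$ and $h\in C_c(\R^n)$. Let $F(\omega)$ be a bounded continuous function of finitely many integrals of $\omega$ against functions in $C_c(\R^n)$. Since ${\sf x}$ has conditional law $\mu_t$,
$$\int\eta(x)\E\big[F(\omega_t^x)\omega_t^x(h)\big]\d x=\E\int\eta(x)F(\omega_t^x)\,h(z_x({\sf x})/\ell)\,\ell^{-n}\d x .$$
The inner integral on the right is uniformly bounded. In it, substitute $x=z_{\sf y}^{-1}(-\ell y)$. The maps $\ell^{-1}z_x\circ z_{\sf y}^{-1}(\ell\,\cdot)$ converge to the translation by $y$, locally uniformly in ${\sf y}\in O$, in $y$ and in their argument. So the continuous mapping theorem applies on the right. On the left we use Lemma \ref{LI} and \eqref{MB}. In the limit,
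$$\int\eta(x)\Q_{\theta(x)}[F(\omega)\omega(h)]\d x=\E\Big[\eta({\sf y})\int F(\tau_{-y}\omega)h(y+v)\d y\Big].$$

Let $m_x(\omega,\d v)$ be the conditional law of $v$ given ${\sf y}=x$ and $\omega$. Use countable determining families of $F$ and $h$, and the stationarity of $\Q_{\theta(x)}$. For a.e.\ $x$ we find
$$\omega=\theta(x)\int\d y\int m_x(\tau_y\omega,\d v)\,\delta_{y+v}\qquad\Q_{\theta(x)}\text{-a.s.}$$
By the scaling property and \eqref{C3}, $\E[|v|^p\mid{\sf y}=x]\ge\theta(x)^{-p/d}\bc^p$. Integrating against $\mu$ proves the claim, and also shows that $\bc<\infty$.

For admissible $m$ and $0\ne h\in C_c^1(\R^n)$, \eqref{AD} gives
$$\Q\Big[\Big|\omega(h)-\int h\Big|\Big]\le\|\nn h\|_{L^1(\R^n)}\int\Q(\d\omega)\int|v|\,m(\omega,\d v).$$
The left side is positive, since $\omega(h)$ has variance $2\int h\,\Phi_\alpha*h>0$. Hence $\bc>0$.

(b) \emph{Upper bound in probability.} Fix $\vv\in(0,1)$ and $R\ge1$. Regard $\chi$ as a function of the radius, and define two continuous partitions of unity:
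$$\chi^x(y)=\ff{\chi(\rho(x,y)/(R\ell))}{\int_M\chi(\rho(x',y)/(R\ell))\d x'},\qquad\upsilon^x(y)=\ff{1_{\{\rho(x,y)\le2R\ell\}}}{{\rm vol}(\rho_y\le2R\ell)} .$$
Thus $\int\chi^x\d x=\int\upsilon^x\d x=1$ everywhere on $M$. For $R\ell\le1$, we have $\chi^x\le C(R\ell)^{-n}$ and $C^{-1}\le\mu(\chi^x)\le C$, with $C$ independent of $R$. Put
\begin{gather*}
k_x=\mu_t(\chi^x)/\mu(\chi^x),\qquad f=\int_Mk_x\chi^x\d x,\\
H_t(x)=\ell^{-p}\,\W_p\big(\chi^x\mu_t+\vv\upsilon^x\mu,\ k_x\chi^x\mu+\vv\upsilon^x\mu\big)^p .
\end{gather*}
Integrating the local couplings over $x$ gives
$$\W_p(\mu_t+\vv\mu,\ f\mu+\vv\mu)^p\le\ell^p\int_MH_t\,\d x .$$
Leaving common mass in place gives
\begin{gather*}
\W_p((1+\vv)\mu_t,\ \mu_t+\vv\mu)\le\vv^{1/p}\W_p(\mu_t,\mu),\\
\W_p(f\mu+\vv\mu,\ (1+\vv)\mu)\le\W_p(f\mu,\mu).
\end{gather*}
By the triangle inequality and \eqref{W2},
\begin{equation}\label{GL}(1-\vv^{1/p})\,W\le\Big(\int_MH_t\,\d x\Big)^{1/p}+p\,\ell^{-1}\|f-1\|_{-1,p}.\end{equation}

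To bound the last term, write $\nn(-\hat L)^{-1}(f-1)(y)=(\mu_t-\mu)(g_y)$, where
$$g_y=\int_M\ff{\chi^x}{\mu(\chi^x)}\Big(\int_0^\infty\nn\hat P_s\chi^x(y)\,\d s\Big)\d x .$$
By \eqref{H1}, $\int_0^\infty|\nn_y\hat p_s(y,\cdot)|\d s\le C\rho_y^{1-n}$. Hence $|g_y|\le C(R\ell+\rho_y)^{1-n}$, and Lemma \ref{LK}(2) gives
\begin{equation}\label{LA}\ell^{-1}\E\|f-1\|_{-1,p}\le CR^{1-d/2}.\end{equation}
This estimate includes the layer along $\partial M$.

Next, $H_t(x)\le(2R)^p\mu_t(\chi^x)$ is bounded in every $L^q$, uniformly in $t$ and $x$, by \eqref{MB}. Let $x\in O$. The map $z_x/\ell$ is asymptotically an isometry from $(\{\rho_x\le2R\ell\},\rho/\ell)$ to the Euclidean ball. Under this map, $\ell^n\chi^x$ tends uniformly to $\chi_R$, and $\upsilon^x\mu$ tends to $\theta(x)\upsilon_R$. The Wasserstein distance on a compact set is weakly continuous. So by Lemma \ref{LI}, for a.e.\ $(x,x')$, the variables $H_t(x)$ and $H_t(x')$ are asymptotically independent, and $H_t(x)$ converges in law to $\theta(x)T_R(\omega/\theta(x))$ with $\omega\sim\Q_{\theta(x)}$. By the scaling property and a second moment computation,
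$$\int_MH_t\,\d x\to\int_M\theta(x)^{1-p/d}\,\Q\big[T_{R\theta(x)^{1/d}}\big]\d x\quad\text{in }L^2 .$$
By Lemma \ref{LW}, the upper limit of the right side as $R\to\infty$ is at most $c_*^p$. In \eqref{GL} and \eqref{LA}, let $t\to\infty$, then $R\to\infty$, and then $\vv\to0$. We conclude that $(W-c_*)^+=o_\P(1)$.

(c) By (b) and \eqref{AP}, $\E(W^p-c_*^p)^+\to0$. Together with (a), this gives $\E|W^p-c_*^p|\to0$. By \eqref{AP} again, $W\to c_*$ in every $L^q$. \qed

\section{Some concrete models}

\paragraph{6.1. Diffusions.} Take $B(r)=r$, so that $\alpha=1$. Theorems \ref{T1}, \ref{T2} and \ref{T3} become the three assertions of Theorem \ref{T0}, with $c_{n,p}=\bc_{n,1,p}$. In particular, for $n\le3$ and any smooth boundary,
$$t\,\E^\nu[\W_2(\mu_t,\mu)^2]\to\E\|\xi_\infty\|_{-1,2}^2=\sum_{i\ge1}\ff{2{\bf V}(\phi_i)}{\lambda_i}$$
uniformly in $\nu\in\PP$. This is the constant $\eta_Z$ of \cite{W}.

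\paragraph{6.2. Critical models.} For the reflecting diffusion in any smooth bounded connected domain $M\subset\R^4$, convex or not, with $\rho$ the intrinsic distance,
$$\ff t{\log t}\W_2(\mu_t,\mu)^2\to\ff{{\rm vol}(M)}{8\pi^2}\quad\text{in every }L^q .$$
For the Cauchy-type process with $B(r)=\sqrt r$ on a three-dimensional manifold, the corresponding limit is ${\rm vol}(M)/(2\pi^2)$.

\paragraph{6.3. The flat torus.} For the diffusion generated by $\Delta$ on $\R^n/\mathbb Z^n$ with $n\ge5$, we obtain $t^{1/(n-2)}\W_p(\mu_t,\mu)\to\bc_{n,1,p}$ in every $L^q$. For all $p\ge1$, this gives the existence of the limit and the concentration asked for in \cite{MT}. The constant here is given by \eqref{C3}; we do not compare it with the one defined in \cite{MT} through bounded domains.

\end{document}
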